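\documentclass{amsart}

\usepackage{enumerate}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}

\title[Mean curvature flow with obstacles without genericity]{BV solutions to mean curvature flow with obstacles without genericity}
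\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that mean curvature flow with obstacles has a BV solution for every initial set of finite perimeter, for arbitrary measurable obstacles, and in every dimension. Neither energy convergence nor non-fattening is assumed, and the result appears to be new even without obstacles. The solutions form an order-preserving semigroup, and their reduced boundaries satisfy Brakke's inequality. It follows that, for the level set flow with continuous data, all but countably many of the levels with finite initial perimeter are BV solutions. An example shows that infinitely many exceptional levels can occur. This sharpens a theorem of Laux and Takasao.

\medskip

\noindent \textbf{Mathematical Subject Classification (MSC2020)}:
53E10 (Primary); 35D30; 35D40; 35K65; 49Q20
\end{abstract}

\maketitle

\section{Introduction and main results}

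A hypersurface that moves by mean curvature develops singularities, and if it is confined by obstacles, it may lose its smoothness as soon as it touches them. The distributional, or BV, solutions of Luckhaus and Sturzenhecker~\cite{LS} describe the motion beyond such events in terms of the enclosed set alone. So far, their existence has been known only under additional assumptions, for instance that the initial set is generic. In this paper we remove these assumptions: a BV solution starts from every set of finite perimeter that is compatible with the obstacles.

The obstacle problem has been treated by minimizing movements in the work of Almeida, Chambolle, and Novaga~\cite{ACN}, and in the class $C^{1,1}$ by Mercier and Novaga~\cite{MN}. Mercier~\cite{Mer} and Ishii, Kamata, and Koike~\cite{IKK} adapted the level set method of~\cite{CGG,ES1} to it. Takasao~\cite{Tak} and Nik and Takasao~\cite{NT} obtained flows that satisfy Brakke's inequality~\cite{Bra} away from the obstacles. Our starting point is the theorem of Laux and Takasao~\cite[Theorem~1.2]{LT} that \emph{almost every} level set of the viscosity solution is a BV solution, provided the initial function is of class $C^2$ and the obstacle functions are of class $C^1$ with finitely many relevant critical points. It builds on results of Evans and Spruck~\cite{ES4} and Ullrich and Laux~\cite{UL}; see also~\cite{KLT} for generic flows with weights.

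More is known when there are no obstacles. The existence theorem of~\cite{LS} assumes that the perimeters of the approximations converge, which De Philippis and Laux~\cite{DL} verified for mean convex sets. Ilmanen~\cite{Ilm} showed that the reduced boundaries form a unit-density Brakke flow if the level set flow does not fatten. Recently, Antonini, De Rosa, Morini, and Stuvard~\cite{ADMS} constructed BV solutions and unit-density Brakke flows for anisotropic energies, again from non-fattening sets. For smooth closed surfaces in $\R^3$, there is the much finer theory of Bamler and Kleiner~\cite{BK}. For general data, the available solutions couple the sets to a varifold that may carry more mass than their boundaries. This is the case for the generalized BV flows of Stuvard and Tonegawa~\cite{ST} and for the solutions of Hensel and Laux~\cite{HL}. De Gennaro and Stuvard~\cite{DS} proved that flat flows are generalized BV flows in dimensions up to seven. The solutions constructed here carry no such hidden mass, whether or not the level set flow fattens.

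Let $\Omega=\T^d$ with $d\geq2$, and let $Q=\Omega\times[0,\infty)$. Given disjoint measurable obstacles $\Phi,\Psi\subset\Omega$, we consider the class
\[
\cX=\{E\subset\Omega \mid P(E)<\infty,\ \Phi\subset E\subset\Psi^c\},
\]
where $P$ is the perimeter. Elements of $\cX$ and their inclusions are understood up to null sets. Our main result is the following.

\begin{theorem}[BV solutions exist for all data]\label{thm:main}
Let $\Phi,\Psi\subset\Omega$ be disjoint and measurable. There are maps $S_t\colon\cX\to\cX$, $t\geq0$, with the following properties.
\begin{enumerate}[(i)]
\item For every $E\in\cX$, the sets $U_t=S_tE$ form a BV solution to mean curvature flow with obstacles $\Phi$ and $\Psi$ and initial datum $E$ in the sense of Definition~\ref{def:BV}. Moreover, $|U_t\triangle U_s|\leq P(E)|t-s|^{1/2}$ for all $s,t\geq0$.
\item Let $\nu$ be the outer normal and $V$ the normal velocity of this solution. For all $0\leq t_1<t_2$ and all non-negative $\zeta\in C^1(Q)$,
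\begin{equation}\label{eq:Brakke}
\int_{\partial^*U_t}\zeta\,d\cH^{d-1}\Big|_{t=t_1}^{t_2}
\leq\int_{t_1}^{t_2}\int_{\partial^*U_t}\big\{\partial_t\zeta+V\nu\cdot\nabla\zeta-V^2\zeta\big\}\,d\cH^{d-1}dt .
\end{equation}
\item We have $S_0=\mathrm{id}$ and $S_{t+s}=S_tS_s$. If $E\subset E'$, then $S_tE\subset S_tE'$.
\end{enumerate}
\end{theorem}

The test function in~\eqref{eq:Brakke} need not vanish on the obstacles. For $\Phi=\Psi=\emptyset$, we obtain the existence of unit-density Brakke flows of boundaries without the non-fattening hypothesis of~\cite{Ilm,ADMS}. Unit density is the hypothesis of Brakke's partial regularity theorem~\cite{Bra,KT}.

\begin{corollary}\label{cor:Rd}
Every bounded set of finite perimeter in $\R^d$ is the initial datum of a BV solution $(U_t)_{t\geq0}$ to mean curvature flow such that $\cH^{d-1}\llcorner\partial^*U_t$ is a Brakke flow.
\end{corollary}

We now return to the setting of~\cite{LT}. Let $g,\phi,\psi\in C(\Omega)$ with $\phi\leq g\leq\psi$. The level set formulation asks for a function $u$ with $\phi\leq u\leq\psi$, $u(\cdot,0)=g$, and
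\begin{equation}\label{eq:levelset}
\partial_tu\leq|\nabla u|\divergence\frac{\nabla u}{|\nabla u|}\quad\text{in }\{u>\phi\},
\qquad
\partial_tu\geq|\nabla u|\divergence\frac{\nabla u}{|\nabla u|}\quad\text{in }\{u<\psi\}.
\end{equation}
This problem has a unique viscosity solution~\cite{Mer,IKK}; the definition is recalled in Appendix~\ref{appendix}. The obstacles for the level $\gamma$ are\footnote{The statement in~\cite{LT} reads $\Psi=\{\psi>\gamma\}$. The constraint $u\leq\psi$, and the normal to $\Psi$ used in the proof there, correspond to~\eqref{eq:obstacles}.}
\begin{equation}\label{eq:obstacles}
\Phi=\{\phi>\gamma\}\qquad\text{and}\qquad\Psi=\{\psi<\gamma\}.
\end{equation}

\begin{theorem}[Every level carries a BV solution]\label{thm:levels}
Let $g,\phi,\psi\in C(\Omega)$ with $\phi\leq g\leq\psi$, and let $u$ be the viscosity solution of~\eqref{eq:levelset}. Let $\gamma\in\R$ be any level for which $E=\{g>\gamma\}$ has finite perimeter, and let $\Phi,\Psi$ be given by~\eqref{eq:obstacles}.
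\begin{enumerate}[(i)]
\item There is a BV solution $(U_t)_{t\geq0}$ with initial datum $E$ that satisfies~\eqref{eq:Brakke} and
\begin{equation}\label{eq:sandwich}
\{u(\cdot,t)>\gamma\}\subset U_t\subset\{u(\cdot,t)\geq\gamma\}\qquad\text{for all }t\geq0.
\end{equation}
\item If $\{u=\gamma\}$ is a null set in $Q$, then $(\{u(\cdot,t)>\gamma\})_{t\geq0}$ is itself a BV solution. This condition excludes at most countably many levels.
\end{enumerate}
\end{theorem}

Finite initial perimeter is part of the definition of a BV solution. By the coarea formula, it holds for almost every $\gamma$ as soon as $g\in BV(\Omega)$. Together with Lemma~\ref{lem:LT} below, Theorem~\ref{thm:levels} therefore contains~\cite[Theorem~1.2]{LT}. The exceptional set in (ii) cannot be dispensed with, even for the data considered there.

\begin{theorem}[Exceptional levels occur]\label{thm:example}
There are $g,\phi,\psi\in C^\infty(\Omega)$, well-prepared in the sense of~\cite[Definition~2.2]{LT}, and infinitely many levels $\gamma$ for which $\{g>\gamma\}$ has finite perimeter but $(\{u(\cdot,t)>\gamma\})_{t\geq0}$ is not a BV solution.
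\end{theorem}

Let us describe the proof of Theorem~\ref{thm:main}. A vanishing-viscosity approximation yields sets $U_t$ together with a surface measure that may exceed their perimeter. We call this a relaxed flow. Ilmanen's idea~\cite{Ilm} is to discard the excess by restarting the flow from $U_t$ at more and more times. This works if restarting does not change the sets, which is where non-fattening enters in~\cite{Ilm,ADMS}. However, it is enough to \emph{select} one relaxed flow $S_tE$ for each $E$ in such a way that $S_{t+s}=S_tS_s$.

We make this selection in two steps. First, we allow the approximate solutions to be cut, that is, to be replaced at finitely many times by their minimum with the mollified characteristic function of a set. The energy density satisfies
\begin{equation}\label{eq:modular}
e_\eps(a\wedge b)+e_\eps(a\vee b)=e_\eps(a)+e_\eps(b),
\end{equation}
and so a cut that removes little volume creates little energy. Since cuts can be superposed, there is a least flow among the limits of cut approximations. It depends monotonically on $E$ and satisfies
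\begin{equation}\label{eq:subsemigroup}
S_{t+s}E\subset S_tS_sE .
\end{equation}
Second, restarting can only enlarge a monotone family that satisfies~\eqref{eq:subsemigroup}. A maximal such family is therefore a semigroup. The $L^1$-estimate for the curvature on which~\cite{ES4,LT} rest is not used.

\begin{remark}
The selection uses an ultrafilter and Zorn's lemma. We do not claim that the semigroup is unique, or that the perimeters converge along any particular scheme. We also leave open whether one can take $U_t=\{u(\cdot,t)>\gamma\}$ at a level that starts as a smooth hypersurface and fattens later. The levels in Theorem~\ref{thm:example} are critical values of $g$.
\end{remark}

\section{Main definitions and notation}

For a set $E$ of finite perimeter, we write $|D\chi_E|=\cH^{d-1}\llcorner\partial^*E$ and $D\chi_E=-\nu_E|D\chi_E|$. The operators $\nabla$ and $\divergence$ act on the space variable. Functions in $C^1_c(Q)$ need not vanish at $t=0$. For a function on $\Omega$ or on $Q$, we set $\|\zeta\|=\sup|\zeta|+\sup|\nabla\zeta|$.

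A \emph{path} is a family $U=(U_t)_{t\geq0}$ of subsets of $\Omega$ such that $\chi_U(x,t):=\chi_{U_t}(x)$ is measurable. Continuity of a path refers to the distance $|U_t\triangle U_s|$. We write $U\subset U'$ if $U_t\subset U_t'$ for all $t$, and $U^n\to U$ if $|U^n_t\triangle U_t|\to0$ locally uniformly in $t$. This convergence is metrizable. We also set
\[
\vol(U)=\int_0^\infty e^{-t}|U_t|\,dt.
\]
Two continuous paths with $U\subset U'$ and $\vol(U)=\vol(U')$ coincide.

A vector field $X\in C^1_c(Q;\R^d)$ is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\int_\Phi\divergence(\eta X(\cdot,t))\,dx\geq0\quad\text{and}\quad\int_\Psi\divergence(\eta X(\cdot,t))\,dx\geq0
\end{equation}
for all $t\geq0$ and all non-negative $\eta\in C^1(\Omega)$. For obstacles of finite perimeter, this means that $X\cdot\nu_\Phi\geq0$ a.e.\ on $\partial^*\Phi$ and $X\cdot\nu_\Psi\geq0$ a.e.\ on $\partial^*\Psi$. Fields that vanish near $\partial\Phi\cup\partial\Psi$ are always admissible.

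\begin{definition}[BV solution, cf.~\cite{LS,LT}]\label{def:BV}
A path $U$ is a BV solution to mean curvature flow with obstacles $\Phi$ and $\Psi$ and initial datum $E\in\cX$ if the following hold.
\begin{enumerate}[(i)]
\item \emph{Constraints.} $U_0=E$, and $U_t\in\cX$ for a.e.\ $t>0$.
\item \emph{Velocity.} With $\lambda=|D\chi_{U_t}|\otimes dt$, there is $V\in L^2(\lambda)$ such that
\begin{equation}\label{eq:velocity}
\int_Q\chi_U\,\partial_t\zeta\,dxdt+\int_E\zeta(\cdot,0)\,dx+\int_Q\zeta V\,d\lambda=0\qquad\text{for all }\zeta\in C^1_c(Q).
\end{equation}
\item \emph{Energy dissipation.} For a.e.\ $T>0$,
\begin{equation}\label{eq:energy}
P(U_T)+\int_{\{t<T\}}V^2\,d\lambda\leq P(E).
\end{equation}
\item \emph{Motion law.} With $\nu=\nu_{U_t}$, every admissible $X$ satisfies
\begin{equation}\label{eq:motion}
\int_Q\big\{(I-\nu\otimes\nu):\nabla X+V\nu\cdot X\big\}\,d\lambda\geq0.
\end{equation}
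\end{enumerate}
\end{definition}

In~\cite[Definition~2.1]{LT}, the obstacles are of class $C^1$ and the sign of $X$ is prescribed only where the flow touches them. For such obstacles, the larger class of test fields comes for free.

\begin{lemma}\label{lem:LT}
Let $\Phi,\Psi$ be open sets with $C^1$ boundaries and disjoint closures. Let $\nu_\Sigma$ be their outer normal on $\Sigma=\partial\Phi\cup\partial\Psi$. Then a BV solution satisfies~\eqref{eq:motion} for every $X\in C^1_c(Q;\R^d)$ with $X\cdot\nu_\Sigma\geq0$ on $\spt\lambda\cap(\Sigma\times[0,\infty))$.
\end{lemma}

\begin{proof}
Let $X=0$ for $t\geq T$. Choose $X_0\in C_c^1(Q;\R^d)$ with $X_0\cdot\nu_\Sigma\geq0$ on $\Sigma$ for all times, and with strict inequality for $t\leq T$. For $\delta>0$, the subset of $\Sigma\times[0,T]$ on which $(X+\delta X_0)\cdot\nu_\Sigma\leq0$ is compact and disjoint from $\spt\lambda$. Let $\eta\in C^1(Q;[0,1])$ vanish on this set and equal $1$ near $\spt\lambda$. Then $\eta(X+\delta X_0)$ is admissible, so~\eqref{eq:motion} holds for $X+\delta X_0$. Now let $\delta\to0$.
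\end{proof}

Next, we introduce an auxiliary notion of solution in the spirit of~\cite{Ilm,HL,ST}. The normal and the velocity are treated as independent variables, which makes all conditions linear. Let $\widehat Q=Q\times\overline{B_1}\times\R$, with points $(x,t,p,v)$, where $B_1$ is the unit ball of $\R^d$.

\begin{definition}[Relaxed flow]\label{def:relaxed}
Let $E\in\cX$ and $\delta\geq0$. Let $w\colon Q\to[0,1]$ be measurable, and let $\mu$ be a non-negative Radon measure on $\widehat Q$ with $\int_{\{t\leq T\}}(1+v^2)\,d\mu<\infty$ for all $T$. We call $(w,\mu)$ a \emph{$\delta$-solution} starting from $E$ if
\begin{gather}
\int_Qw\divergence X\,dxdt=\int p\cdot X\,d\mu,\tag{R1}\label{R1}\\
\Big|\int_Qw\,\partial_t\zeta\,dxdt+\int_E\zeta(\cdot,0)\,dx+\int\zeta v\,d\mu\Big|\leq\delta\|\zeta\|\tag{R2}\label{R2}
\end{gather}
for all $X\in C^1_c(Q;\R^d)$ and $\zeta\in C^1_c(Q)$, and
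\begin{gather}
\int\big\{(I-p\otimes p):\nabla X+vp\cdot X\big\}\,d\mu\geq0,\tag{R3}\label{R3}\\
\int\big\{\partial_t\zeta+vp\cdot\nabla\zeta-v^2\zeta\big\}\,d\mu+\int_\Omega\zeta(\cdot,0)\,d|D\chi_E|\geq-\delta\|\zeta\|\tag{R4}\label{R4}
\end{gather}
for all admissible $X$ and all non-negative $\zeta\in C^1_c(Q)$.

A \emph{relaxed flow} starting from $E$ is a continuous path $U$ in $\cX$ such that $U_0=E$ and $(\chi_U,\mu)$ is a $0$-solution for some $\mu$. The set of these paths is denoted by $\cR(E)$.
\end{definition}

The link to viscosity solutions will be made through smooth barriers, as in De Giorgi's approach~\cite{BN}. For $\xi\in\R^d$, let
\[
N(\xi)=\{q\in\overline{B_1}\mid\xi=|\xi|q\}.
\]
Thus $N(\xi)=\{\xi/|\xi|\}$ for $\xi\neq0$ and $N(0)=\overline{B_1}$. The graph of $N$ is closed.

\begin{definition}[Barriers]\label{def:barrier}
A \emph{barrier} is a function $\beta\in C^\infty(\Omega\times[0,\tau])$, $\tau>0$, such that at every point of $\{\beta=0\}$,
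\begin{equation}\label{eq:barrier}
\partial_t\beta<(I-q\otimes q):\nabla^2\beta\qquad\text{for all }q\in N(\nabla\beta).
\end{equation}
A path $U$ \emph{respects barriers} if the following hold for every barrier $\beta$.
\begin{enumerate}[(a)]
\item If $\beta<0$ on $\overline\Psi\times[0,\tau]$ and $\{\beta(\cdot,0)>0\}\subset U_0$, then $\{\beta(\cdot,t)>0\}\subset U_t$ for all $t\leq\tau$.
\item If $\beta<0$ on $\overline\Phi\times[0,\tau]$ and $\{\beta(\cdot,0)>0\}\subset U_0^c$, then $\{\beta(\cdot,t)>0\}\subset U_t^c$ for all $t\leq\tau$.
\end{enumerate}
\end{definition}

Finally, we fix the approximation. The parameter $\eps$ ranges over $\{1/n\mid n\geq3\}$, and we fix a free ultrafilter $\mathscr U$ on this set. Every family indexed by $\eps$ in a compact metric space has a limit along $\mathscr U$. This lets us pass to the limit consistently for all data at once.

Let $\rho_\eps\geq0$ be a standard mollifier supported in $B_\eps$, and write $\chi_A^\eps=\rho_\eps*\chi_A$. Set
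\[
r_\eps=\eps+\sup_{|y|\leq\eps}\big(|\Phi\triangle(\Phi+y)|+|\Psi\triangle(\Psi+y)|\big),\qquad\Lambda_\eps=r_\eps^{-1/2}.
\]
We will only use that $\Lambda_\eps\to\infty$ and $\Lambda_\eps r_\eps\to0$. With $|p|_\eps=\sqrt{\eps^2+|p|^2}$, we consider the equation of Evans and Spruck~\cite{ES1} with a forcing term that replaces the obstacles, as in~\cite{MN,Tak}:
\begin{equation}\label{eq:approx}
\partial_tu_\eps=|\nabla u_\eps|_\eps\Big(\divergence\frac{\nabla u_\eps}{|\nabla u_\eps|_\eps}+f_\eps\Big),
\qquad f_\eps=\Lambda_\eps(\chi_\Phi^\eps-\chi_\Psi^\eps).
\end{equation}
We write $\nu_\eps=-\nabla u_\eps/|\nabla u_\eps|_\eps$ and $V_\eps=\partial_tu_\eps/|\nabla u_\eps|_\eps$, so that~\eqref{eq:approx} reads $V_\eps=-\divergence\nu_\eps+f_\eps$.

A \emph{profile} is a non-decreasing function $F\in C^\infty(\R)$ with $F=0$ on $(-\infty,0]$ and $F=1$ on $[1,\infty)$. Given a profile, we define the energy density of a Lipschitz function $a$ on $\Omega$ by
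\[
e_\eps(a)=F'(a)|\nabla a|_\eps+W_\eps(x,F(a)),\qquad
W_\eps(x,z)=\Lambda_\eps\big\{\chi_\Phi^\eps(x)(1-z)+\chi_\Psi^\eps(x)z\big\}.
\]
Then $\partial_zW_\eps=-f_\eps$ and $e_\eps(a)\geq|\nabla F(a)|$, and~\eqref{eq:modular} holds almost everywhere.

\section{Estimates and compactness}\label{sec:estimates}

\subsection{Relaxed flows}
Let $(w,\mu)$ be a $\delta$-solution starting from $E$. Taking $\zeta(t)=\int_t^\infty\theta\,ds$ in~\eqref{R4}, with $0\leq\theta\in C_c([0,\infty))$, gives
$\int(\theta+v^2\zeta)\,d\mu\leq(P(E)+\delta)\int_0^\infty\theta\,dt$. Hence
\begin{equation}\label{eq:apriori}
\mu(\{t_1\leq t\leq t_2\})\leq(P(E)+\delta)(t_2-t_1)\qquad\text{and}\qquad\int v^2\,d\mu\leq P(E)+\delta .
\end{equation}

\begin{lemma}\label{lem:closure}
Let $\delta_n\to\delta$ and $w_n\to w$ in $L^1_{loc}(Q)$, and let $\sup_n\int_{\{t\leq T\}}(1+v^2)\,d\mu_n<\infty$ for every $T$. Suppose that $(w_n,\mu_n)$ satisfies \eqref{R1}--\eqref{R4} with $\delta_n$, up to errors that tend to zero for each fixed test function. Then a subsequence of $(\mu_n)$ converges weakly-$*$ to a measure $\mu$, and $(w,\mu)$ is a $\delta$-solution.
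\end{lemma}

\begin{proof}
The subsequence exists by the mass bound. Apart from $v^2\zeta$, all integrands are continuous, vanish for large $t$, and grow at most linearly in $v$. Their integrals converge because the second moments are bounded. The integral of $v^2\zeta\geq0$ is lower semicontinuous, which suffices for~\eqref{R4}.
\end{proof}

For $\delta_n$-solutions, the bound required in this lemma follows from~\eqref{eq:apriori}. Now let $U\in\cR(E)$ have the measure $\mu$, let $\bar\mu$ be the marginal of $\mu$ on $Q$, and let $\lambda=|D\chi_{U_t}|\otimes dt$. By~\eqref{R1}, the marginal of $p\mu$ is the negative spatial gradient of $\chi_U$. Slicing in time and using $|p|\leq1$, we obtain
\begin{equation}\label{eq:marginal}
\text{the marginal of $p\mu$ on $Q$ is $\nu\lambda$},\qquad\text{and}\qquad\lambda\leq\bar\mu .
\end{equation}

\begin{lemma}\label{lem:relaxed}
Let $E\in\cX$.
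\begin{enumerate}[(i)]
\item Let $U\in\cR(E)$ have the measure $\mu$. For $s>0$ and $\zeta\in C^1(Q)$,
\begin{align}
\int_{U_t}\zeta\,dx\Big|_{t=0}^{s}&=\int_0^s\int_{U_t}\partial_t\zeta\,dxdt+\int_{\{t<s\}}\zeta v\,d\mu,\label{eq:stop1}\\
\int_\Omega\zeta\,d|D\chi_{U_t}|\,\Big|_{t=0}^{s}&\leq\int_{\{t<s\}}\big\{\partial_t\zeta+vp\cdot\nabla\zeta-v^2\zeta\big\}\,d\mu\qquad\text{if }\zeta\geq0.\label{eq:stop2}
\end{align}
In particular, $P(U_t)\leq P(E)$ and $|U_t\triangle U_s|\leq P(E)|t-s|^{1/2}$ for all $s,t\geq0$.
\item Let also $U'\in\cR(U_s)$ have the measure $\mu'$. The path that equals $U_t$ for $t\leq s$ and $U'_{t-s}$ for $t\geq s$ belongs to $\cR(E)$. A measure for it is the sum of $\mu\llcorner\{t<s\}$ and the translate of $\mu'$ by the time $s$.
\item $\cR(E)$ is compact.
\item Let $\mathcal D\subset\cR(E)$ be non-empty and directed upwards by inclusion. There is an increasing sequence in $\mathcal D$ whose union $\bar U$ belongs to $\cR(E)$ and contains every member of $\mathcal D$. Thus, for each $t$, the set $\bar U_t$ is the least upper bound of $\{U_t\mid U\in\mathcal D\}$. We write $\bar U=\sup\mathcal D$.
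\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Argument for (i).} Let $\theta_h(t)$ be smooth and non-increasing, with $\theta_h=1$ on $[0,s]$ and $\theta_h=0$ on $[s+h,\infty)$. We test~\eqref{R2} and~\eqref{R4} with $\theta_h\zeta$ and let $h\to0$. By~\eqref{eq:apriori}, $\mu(\{t=s\})=0$. The continuity of $U$ gives~\eqref{eq:stop1}. For $\zeta\geq0$, \eqref{eq:marginal} and the lower semicontinuity of the weighted perimeter give
\[
\liminf_{h\to0}\int|\theta_h'|\zeta\,d\mu\geq\liminf_{h\to0}\int_Q|\theta_h'|\zeta\,d\lambda\geq\int_\Omega\zeta(\cdot,s)\,d|D\chi_{U_s}|,
\]
and~\eqref{eq:stop2} follows. The choice $\zeta=1$ bounds the perimeter. By~\eqref{eq:stop1} with time-independent $\zeta$, we have $|U_{t_2}\triangle U_{t_1}|\leq\int_{\{t_1\leq t<t_2\}}|v|\,d\mu$. The H\"older bound now follows from~\eqref{eq:apriori}.

\emph{Argument for (ii).} If $X$ is admissible, so is $\theta_hX$. Hence~\eqref{R1} and~\eqref{R3} remain true when the integrals are restricted to $\{t<s\}$. We add these two relations, as well as~\eqref{eq:stop1} and~\eqref{eq:stop2}, to the corresponding conditions for $(\chi_{U'},\mu')$. The terms at time $s$ cancel.

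\emph{Argument for (iii).} By (i), compactness in $BV$, and the Arzel\`a--Ascoli theorem, every sequence in $\cR(E)$ has a subsequence that converges to a continuous path in $\cX$. By Lemma~\ref{lem:closure}, the limit is a relaxed flow.

\emph{Argument for (iv).} Choose an increasing sequence $U^n\in\mathcal D$ with $\vol(U^n)\to\sup_{\mathcal D}\vol$. Its union $\bar U$ lies in $\cR(E)$ by (iii). For $U\in\mathcal D$, directedness gives $\vol(U\cup U^n)\leq\vol(\bar U)$. Hence $\vol(U\cup\bar U)\leq\vol(\bar U)$, and so $U\subset\bar U$.
\end{proof}

The next lemma is the avoidance principle for Brakke flows~\cite{Ilm,AS} in our setting. It concerns the case of a single obstacle.

\begin{lemma}\label{lem:avoid}
If $\Phi=\emptyset$, every relaxed flow satisfies condition (a) of Definition~\ref{def:barrier}. If $\Psi=\emptyset$, every relaxed flow satisfies condition (b).
\end{lemma}

\begin{proof}
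Passing to complements and replacing $(p,v)$ by $(-p,-v)$ exchanges the roles of the obstacles, so it suffices to prove the first claim. Let $\beta$ be as in (a), and write $A_p=I-p\otimes p\geq0$. We claim that, for large $M$,
\begin{equation}\label{eq:M}
4\beta\,(\partial_t\beta-A_p:\nabla^2\beta)<12\,A_p\nabla\beta\cdot\nabla\beta+M\beta^2
\qquad\text{on }\{\beta>0\},\text{ for all }|p|\leq1.
\end{equation}
Otherwise, for each $M=n$, the inequality fails at some $(x_n,t_n,p_n)$. At this point $\partial_t\beta\geq A_{p_n}:\nabla^2\beta$, and both $\beta$ and $A_{p_n}\nabla\beta\cdot\nabla\beta$ are at most $C/n$. At a limit point we have $\beta=0$, $\partial_t\beta\geq A_p:\nabla^2\beta$, and $|p\cdot\nabla\beta|=|\nabla\beta|$. Thus $p$ or $-p$ lies in $N(\nabla\beta)$, which contradicts~\eqref{eq:barrier}.

Let $\zeta=(\tau-t)^2e^{-Mt}\beta_+^4$ for $t\leq\tau$, and $\zeta=0$ for $t>\tau$. By~\eqref{eq:M}, the function $\partial_t\zeta-A_p:\nabla^2\zeta$ is negative on $\{\zeta>0\}$, and it vanishes elsewhere. The field $X=-\nabla\zeta$ is admissible because it vanishes near $\overline\Psi$. Moreover, $\zeta(\cdot,0)=0$ holds $|D\chi_{U_0}|$-a.e., since the open set $\{\beta(\cdot,0)>0\}$ is contained in $U_0$. Adding~\eqref{R3} and~\eqref{R4}, we get
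\[
\int\big\{\partial_t\zeta-A_p:\nabla^2\zeta\big\}\,d\mu\geq0,
\]
so that $\mu(\{\zeta>0\})=0$. Now~\eqref{R1} with $X=\nabla\zeta$ and~\eqref{R2} yield
\[
\int_Q(1-\chi_U)(\partial_t\zeta-\Delta\zeta)\,dxdt=0.
\]
The second factor is the function above with $p=0$. Hence $\chi_U=1$ a.e.\ on $\{\zeta>0\}$, and (a) follows from the continuity of $U$.
\end{proof}

\subsection{Balance laws for the approximation}
Cuts produce functions that are only Lipschitz. We therefore record the standard theory for~\eqref{eq:approx} in the following form.

\begin{lemma}\label{lem:pde}
For Lipschitz initial data $a$, equation~\eqref{eq:approx} has a unique solution $u_\eps\in C(Q)\cap C^\infty(\Omega\times(0,\infty))$. It is non-decreasing in $a$ and in the forcing term. Its gradient is bounded on bounded time intervals, and $\nabla u_\eps(\cdot,t)\to\nabla a$ in $L^2$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
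Let $u_\eps$ and $\tilde u_\eps$ be solutions with forcing terms $f_\eps\leq\tilde f_\eps$, and let $c>0$. Then $u_\eps-\tilde u_\eps-ct$ cannot attain its maximum over $\Omega\times[0,T]$ at a positive time. This gives monotonicity, uniqueness, and contraction in the maximum norm.

For smooth $a$, the maximum principle for $|\nabla u_\eps|_\eps^2$ gives
$|\nabla u_\eps|_\eps\leq e^{t\|\nabla f_\eps\|_\infty}\max|\nabla a|_\eps$.
The equation is thus uniformly parabolic on bounded time intervals. The classical theory~\cite[Chapter~VI]{LSU} provides a global smooth solution, and bounds for its derivatives at positive times that depend on $a$ only through its Lipschitz norm. In addition, $\int_\Omega(|\nabla u_\eps|_\eps-f_\eps u_\eps)\,dx$ is non-increasing in time.

For Lipschitz $a$, we mollify and pass to the limit. The resulting solution satisfies
$\limsup_{t\downarrow0}\int_\Omega|\nabla u_\eps|_\eps\,dx\leq\int_\Omega|\nabla a|_\eps\,dx$.
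Since $\nabla u_\eps(\cdot,t)\rightharpoonup\nabla a$ and $|\cdot|_\eps$ is uniformly convex on bounded sets, the gradients converge strongly.
\end{proof}

In the rest of this subsection, a profile $F$ is fixed and constants may depend on it. For a solution $u_\eps$, we abbreviate
\[
w_\eps=F(u_\eps),\qquad m_\eps=F'(u_\eps)|\nabla u_\eps|_\eps,\qquad e_\eps=e_\eps(u_\eps)=m_\eps+W_\eps(x,w_\eps).
\]

\begin{lemma}\label{lem:identities}
At positive times, we have
\begin{align}
\nabla w_\eps=-m_\eps\nu_\eps,\qquad\partial_tw_\eps&=m_\eps V_\eps,\label{eq:id1}\\
\partial_te_\eps+\divergence(m_\eps V_\eps\nu_\eps)&\leq-(1-\eps)m_\eps V_\eps^2+C\eps^2,\label{eq:id2}\\
\divergence(e_\eps I-m_\eps\nu_\eps\otimes\nu_\eps)&=m_\eps V_\eps\nu_\eps-\eps^2F''(u_\eps)\nu_\eps+(\nabla_xW_\eps)(x,w_\eps).\label{eq:id3}
\end{align}
\end{lemma}

\begin{proof}
We drop the index $\eps$ from the functions. The identities~\eqref{eq:id1} are the chain rule. We will use that $|\nabla u|_\eps+\nabla u\cdot\nu=\eps^2/|\nabla u|_\eps$. Adding
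\begin{align*}
\partial_te&=F''\,\partial_tu\,|\nabla u|_\eps-F'\,\nu\cdot\nabla\partial_tu-fF'\,\partial_tu,\\
\divergence(mV\nu)&=F''\,\partial_tu\,\nabla u\cdot\nu+F'\,\nu\cdot\nabla\partial_tu+F'\,\partial_tu\divergence\nu,
\end{align*}
we obtain $\partial_te+\divergence(mV\nu)=\eps^2F''V-mV^2$. Since $F'\geq0$ and $F'''$ is bounded, we have $|F''|^2\leq CF'$. Together with $m\geq\eps F'$, this gives
$\eps^2|F''V|\leq\eps^2F'V^2+C\eps^2\leq\eps mV^2+C\eps^2$, which proves~\eqref{eq:id2}. Similarly, \eqref{eq:id3} is the sum of
\begin{align*}
\nabla e&=F''|\nabla u|_\eps\nabla u-F'\,\nabla^2u\,\nu-fF'\,\nabla u+(\nabla_xW)(x,w),\\
-\divergence(m\nu\otimes\nu)&=F''(\nabla u\cdot\nu)\nabla u+F'\,\nabla^2u\,\nu+F'(\divergence\nu)\nabla u.\qedhere
\end{align*}
\end{proof}

The next lemma explains the choice of $\Lambda_\eps$. Its second part is a commutator estimate of the type used in~\cite{DiL}.

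\begin{lemma}\label{lem:mollify}
\begin{enumerate}[(i)]
\item For $A\in\cX$, we have $F(\chi_A^\eps)\to\chi_A$ in $L^1$ and $e_\eps(\chi_A^\eps)\,dx\rightharpoonup|D\chi_A|$ weakly-$*$ as measures.
\item For admissible $X$ and measurable $w\colon\Omega\to[0,1]$, we have
\[
\int_\Omega X(x,t)\cdot(\nabla_xW_\eps)(x,w)\,dx\leq C\|\nabla X\|_\infty\Lambda_\eps r_\eps\qquad\text{for all }t\geq0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Argument for (i).} Let $L=\max F'\geq1$. Then $\|F(\chi^\eps_A)-\chi_A\|_{L^1}\leq L\eps P(A)$. Since $\chi_\Phi(1-\chi_A)=\chi_\Psi\chi_A=0$, it follows that
\[
\int_\Omega W_\eps(x,F(\chi_A^\eps))\,dx\leq C(1+P(A))\Lambda_\eps r_\eps\to0.
\]
The function $G(z)=Lz-F(z)$ is non-decreasing, and $G(\chi_A^\eps)\to(L-1)\chi_A$ in $L^1$. By lower semicontinuity,
\[
\limsup_{\eps\to0}\int_\Omega|\nabla F(\chi_A^\eps)|\,dx
=\limsup_{\eps\to0}\int_\Omega\big\{L|\nabla\chi_A^\eps|-|\nabla G(\chi_A^\eps)|\big\}\,dx\leq P(A).
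\]
Hence every weak-$*$ limit point of $e_\eps(\chi_A^\eps)\,dx$ has mass at most $P(A)$. It also dominates $|D\chi_A|$, again by lower semicontinuity, and so it equals $|D\chi_A|$.

\emph{Argument for (ii).} We suppress $t$. By~\eqref{eq:admissible} with $\eta=\rho_\eps(x-\cdot)$,
\[
X(x)\cdot\nabla\chi_\Phi^\eps(x)=-\int_\Phi\divergence_y\big[\rho_\eps(x-y)X(x)\big]\,dy\leq\int_\Phi K(x,y)\,dy,
\]
where $K(x,y)=\divergence_y[\rho_\eps(x-y)(X(y)-X(x))]$. This kernel has integral zero in $y$, vanishes for $|x-y|>\eps$, and is bounded by $C\eps^{-d}\|\nabla X\|_\infty$. The right-hand side thus equals $\int(\chi_\Phi(y)-\chi_\Phi(x))K(x,y)\,dy$, and its $L^1$-norm is at most $C\|\nabla X\|_\infty r_\eps$. The same holds for $\Psi$. The claim follows since the weights $1-w$ and $w$ lie in $[0,1]$.
\end{proof}

\subsection{Approximations with cuts}
A \emph{plan} is a finite subset $\sigma$ of $(0,\infty)\times\cX$. An element $(s,A)$ of $\sigma$ is called a cut at time $s$. For $E\in\cX$, we define $u_\eps=u_\eps[E,\sigma]$ as follows. It starts from $\chi_E^\eps$, solves~\eqref{eq:approx} between the cut times, and is continuous from the left in time. At a cut time $s$, it is restarted from
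\[
u_\eps(\cdot,s+)=u_\eps(\cdot,s)\wedge\min_{(s,A)\in\sigma}\chi_A^\eps .
\]
Fix a profile $F$. By Lemma~\ref{lem:pde}, we may integrate~\eqref{eq:id2} between consecutive cut times. For non-negative $\zeta\in C^1(Q)$, this gives
\begin{equation}\label{eq:balance}
\begin{split}
\int_\Omega\zeta e_\eps\,dx\Big|_{t=0}^{T}
\leq{}&\int_0^T\int_\Omega\big\{e_\eps\partial_t\zeta+m_\eps V_\eps\nu_\eps\cdot\nabla\zeta-(1-\eps)m_\eps V_\eps^2\zeta+C\eps^2\zeta\big\}\,dxdt\\
&+\sum_{s<T}\int_\Omega\zeta(\cdot,s)\big\{e_\eps(\cdot,s+)-e_\eps(\cdot,s)\big\}\,dx,
\end{split}
\end{equation}
where the sum runs over the cut times. By~\eqref{eq:modular}, a cut $(s,A)$ increases the energy density by at most $e_\eps(\chi_A^\eps)$. Taking $\zeta=1$ and using Lemma~\ref{lem:mollify}(i), we obtain the rough bound
\begin{equation}\label{eq:rough}
\sup_{t\leq T}\int_\Omega e_\eps\,dx+\int_0^T\int_\Omega m_\eps V_\eps^2\,dxdt\leq C(T,E,\sigma,F).
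\end{equation}
In particular, for each $t$, the functions $F(u_\eps(\cdot,t))$ are bounded in $BV(\Omega)$ and have an $L^1$-limit along $\mathscr U$.

To obtain sets from these limits, we fix a profile $F_0$ that vanishes on $(-\infty,\frac12]$ and put
\[
F_k(z)=F_0(2^kz),\qquad w^k(\cdot,t)=\lim_{\mathscr U}F_k(u_\eps(\cdot,t)).
\]
The relations $F_k\leq F_{k+1}$ and $F_k(1-F_{k+1})=0$ are inherited by the functions $w^k$. Therefore $w^k(\cdot,t)$ increases, as $k\to\infty$, to the characteristic function of a set, which we denote by $U_t[E,\sigma]$. An inequality between two approximations that holds for all $\eps$ implies the corresponding inclusion between these sets. In particular, by Lemma~\ref{lem:pde},
\begin{equation}\label{eq:monotone}
U[E,\sigma]\subset U[E',\sigma']\qquad\text{if }E\subset E'\text{ and }\sigma\supset\sigma'.
\end{equation}

We measure the effect of a cut by a modulus of lower semicontinuity. For $A\in\cX$ and $r\geq0$, let
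\[
\omega_A(r)=r+\sup\Big\{\int_\Omega\eta\,d|D\chi_A|-\int_\Omega\eta\,d|Dh|\Big\},
\]
where the supremum runs over all $h\in BV(\Omega)$ with $\|h-\chi_A\|_{L^1}\leq r$ and all non-negative $\eta\in C^1(\Omega)$ with $\|\eta\|\leq1$. The supremum is non-negative and non-decreasing in $r$. Furthermore,
\begin{equation}\label{eq:omega}
\omega_A(r)\to0\qquad\text{as }r\to0.
\end{equation}
Indeed, the weights $\eta$ form a precompact subset of $C(\Omega)$, and $\int\eta\,d|Dh|$ is jointly lower semicontinuous under uniform convergence of $\eta\geq0$ and $L^1$-convergence of $h$. We define
\[
\cost(E,\sigma)=\sum_{(s,A)\in\sigma}\omega_A\big(|U_s[E,\sigma]\setminus A|\big).
\]
The point of this definition is that no summand increases when the flow is made smaller. The following key estimate shows that the cost controls all errors created by the cuts.

\begin{proposition}\label{prop:cuts}
Let $U=U[E,\sigma]$ and $\delta=\cost(E,\sigma)$. Then $U$ is a path in $\cX$ with $U_0=E$ and
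\begin{equation}\label{eq:cutbounds}
P(U_t)\leq P(E)+\delta,\qquad|U_t\triangle U_s|\leq(P(E)+\delta)|t-s|^{1/2}+\delta\qquad\text{for all }s,t\geq0.
\end{equation}
Moreover, $(\chi_U,\mu)$ is a $\delta$-solution starting from $E$ for some measure $\mu$.
\end{proposition}

\begin{proof}
Fix $k$, and let $F=F_k$ and $w=w^k$. By~\eqref{eq:id1} and~\eqref{eq:rough}, the maps $t\mapsto w_\eps(\cdot,t)\in L^1(\Omega)$ are uniformly H\"older continuous on each bounded interval $(t_1,t_2]$ whose interior contains no cut time. Choose an ordinary sequence $\eps\to0$ along which $w_\eps(\cdot,t)\to w(\cdot,t)$ in $L^1$ for all rational $t$. The convergence then holds for every $t$, and hence also in $L^1_{loc}(Q)$. We work along this sequence. Since $\Lambda_\eps\to\infty$, the bound~\eqref{eq:rough} implies $\chi_\Phi\leq w(\cdot,t)\leq1-\chi_\Psi$. Also $w(\cdot,0)=\chi_E$.

\emph{Step 1: A single cut.} We perform simultaneous cuts one after the other. Let $(s,A)\in\sigma$, let $a_\eps=\chi_A^\eps$, and let $b_\eps\leq u_\eps(\cdot,s)$ be the function to which this cut is applied. We have
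\[
0\leq F(b_\eps)-F(a_\eps\wedge b_\eps)=F(a_\eps\vee b_\eps)-F(a_\eps)\leq\big(w_\eps(\cdot,s)-F(a_\eps)\big)_+ .
\]
The right-hand side converges in $L^1$ to $(w(\cdot,s)-\chi_A)_+\leq\chi_{U_s\setminus A}$. Therefore
\begin{equation}\label{eq:jump1}
\limsup_{\eps\to0}\|F(b_\eps)-F(a_\eps\wedge b_\eps)\|_{L^1}\leq|U_s\setminus A|\leq\omega_A(|U_s\setminus A|).
\end{equation}
Moreover, the sequence $F(a_\eps\vee b_\eps)$ is bounded in $BV(\Omega)$, and each of its limit points $h$ satisfies $\|h-\chi_A\|_{L^1}\leq|U_s\setminus A|$. By~\eqref{eq:modular},
\[
e_\eps(a_\eps\wedge b_\eps)-e_\eps(b_\eps)=e_\eps(a_\eps)-e_\eps(a_\eps\vee b_\eps)\leq e_\eps(a_\eps)-|\nabla F(a_\eps\vee b_\eps)|.
\]
Lemma~\ref{lem:mollify}(i), lower semicontinuity, and the definition of $\omega_A$ now give
\begin{equation}\label{eq:jump2}
\limsup_{\eps\to0}\int_\Omega\eta\,\big\{e_\eps(a_\eps\wedge b_\eps)-e_\eps(b_\eps)\big\}\,dx\leq\|\eta\|\,\omega_A(|U_s\setminus A|)
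\end{equation}
for every non-negative $\eta\in C^1(\Omega)$.

\emph{Step 2: The limit $\eps\to0$.} By~\eqref{eq:balance} with $\zeta=1$ and~\eqref{eq:jump2}, each of the two terms on the left of~\eqref{eq:rough} is at most $P(E)+\delta+o(1)$. With~\eqref{eq:id1}, the Cauchy--Schwarz inequality, and~\eqref{eq:jump1}, we deduce that
\begin{equation}\label{eq:wbounds}
|Dw(\cdot,t)|(\Omega)\leq P(E)+\delta,\qquad\|w(\cdot,t)-w(\cdot,s)\|_{L^1}\leq(P(E)+\delta)|t-s|^{1/2}+\delta .
\end{equation}
Define measures $\mu_\eps$ on $\widehat Q$ by
\[
\int\varphi\,d\mu_\eps=\int_Q\big\{\varphi(x,t,\nu_\eps,V_\eps)\,m_\eps+\varphi(x,t,0,0)\,W_\eps(x,w_\eps)\big\}\,dxdt .
\]
By~\eqref{eq:rough}, they satisfy the bound in Lemma~\ref{lem:closure}. The pair $(w_\eps,\mu_\eps)$ satisfies~\eqref{R1} exactly, by~\eqref{eq:id1}. It satisfies the other three conditions up to errors that vanish for each fixed test function. For~\eqref{R2}, this follows from~\eqref{eq:id1} and~\eqref{eq:jump1}. For~\eqref{R3}, it follows from~\eqref{eq:id3} and Lemma~\ref{lem:mollify}(ii). For~\eqref{R4}, it follows from~\eqref{eq:balance}, \eqref{eq:rough}, \eqref{eq:jump2}, and Lemma~\ref{lem:mollify}(i). Hence $(w^k,\mu^k)$ is a $\delta$-solution for some measure $\mu^k$.

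\emph{Step 3: The limit $k\to\infty$.} The constraints and the bounds~\eqref{eq:wbounds} do not depend on $k$, and they pass to the limit $\chi_U$. A second application of Lemma~\ref{lem:closure} provides $\mu$.
\end{proof}

\section{Existence theorem}

Let $E\in\cX$, and let $\sigma_n$ be plans with $\cost(E,\sigma_n)\to0$. By~\eqref{eq:cutbounds}, a subsequence of $U[E,\sigma_n]$ converges at all rational times, and then locally uniformly to a continuous path. By Proposition~\ref{prop:cuts} and Lemma~\ref{lem:closure}, this path belongs to $\cR(E)$. We denote by $\cL(E)\subset\cR(E)$ the set of all limits that arise in this way. It contains $U[E,\emptyset]$. It is closed by a diagonal argument, and hence compact.

\begin{lemma}\label{lem:respect}
Every $U\in\cL(E)$ respects barriers.
\end{lemma}

\begin{proof}
Let $U=\lim U[E,\sigma_n]$ with $\cost(E,\sigma_n)\to0$. We repeat the construction of Section~\ref{sec:estimates} with the obstacles $\emptyset$ and $\Psi$, keeping $\Lambda_\eps$ and the plans. The forcing term becomes smaller. By Lemma~\ref{lem:pde}, so do the sets, and therefore also the costs. In the limit, we obtain a relaxed flow $U'\subset U$ that starts from $E$ and has the obstacles $\emptyset$ and $\Psi$. By Lemma~\ref{lem:avoid}, $U'$ satisfies (a), and hence so does $U$.

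Likewise, the construction with the obstacles $\Phi$ and $\emptyset$ and with the empty plan gives a relaxed flow $U''\supset U[E,\emptyset]\supset U$ starting from $E$. It satisfies (b), and hence so does $U$.
\end{proof}

Let $\mathcal S$ be the set of all families $S=(S_t)_{t\geq0}$ of maps $\cX\to\cX$ with the following properties:
\begin{enumerate}
\item[(S1)] For each $E\in\cX$, the path $(S_tE)_{t\geq0}$ belongs to $\cR(E)$ and respects barriers.
\item[(S2)] If $E\subset E'$, then $S_tE\subset S_tE'$ for all $t\geq0$.
\item[(S3)] $S_{t+s}E\subset S_tS_sE$ for all $s,t\geq0$ and $E\in\cX$.
\end{enumerate}

\begin{proposition}\label{prop:least}
Each $\cL(E)$ has a least element $(S^0_tE)_{t\geq0}$, and $S^0\in\mathcal S$.
\end{proposition}

\begin{proof}
Let $U$ minimize $\vol$ over the compact set $\cL(E)$. Let $E\subset E'\in\cX$ and $U'\in\cL(E')$, and let $\sigma_n$ and $\sigma_n'$ be plans of vanishing cost that generate $U$ and $U'$. By~\eqref{eq:monotone},
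\[
U[E,\sigma_n\cup\sigma_n']\subset U[E,\sigma_n]\cap U[E',\sigma_n'],
\]
and consequently
\[
\cost(E,\sigma_n\cup\sigma_n')\leq\cost(E,\sigma_n)+\cost(E',\sigma_n')\to0.
\]
Thus $\cL(E)$ contains a path $U''\subset U\cap U'$. By minimality, $U''=U$, so that $U\subset U'$. The case $E'=E$ shows that $U$ is the least element of $\cL(E)$, and the general case gives (S2). Property (S1) holds by Lemma~\ref{lem:respect}.

For (S3), we may assume that $s,t>0$. Let $A=S^0_sE$, and let $\tilde\sigma_n$ be plans of vanishing cost that generate $(S^0_tA)_{t\geq0}$. Consider
\[
\hat\sigma_n=\sigma_n\cup\{(s,A)\}\cup\{(s+s',A')\mid(s',A')\in\tilde\sigma_n\}.
\]
We have $u_\eps[E,\hat\sigma_n](\cdot,s+)\leq\chi_A^\eps$, and after time $s$ this approximation undergoes all the translated cuts of $\tilde\sigma_n$. Hence Lemma~\ref{lem:pde} gives
\begin{equation}\label{eq:shift}
U_{s+t}[E,\hat\sigma_n]\subset U_t[A,\tilde\sigma_n]\qquad\text{for all }t>0.
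\end{equation}
Since also $U[E,\hat\sigma_n]\subset U[E,\sigma_n]$, we find that
\[
\cost(E,\hat\sigma_n)\leq\cost(E,\sigma_n)+\omega_A\big(|U_s[E,\sigma_n]\setminus A|\big)+\cost(A,\tilde\sigma_n).
\]
The middle term tends to zero by~\eqref{eq:omega}, because $U_s[E,\sigma_n]\to A$. A subsequence of $U[E,\hat\sigma_n]$ therefore converges to some $\hat U\in\cL(E)$. By~\eqref{eq:shift}, we conclude that $S^0_{s+t}E\subset\hat U_{s+t}\subset S^0_tA$.
\end{proof}

We now turn the inclusion (S3) into an equality.

\begin{proposition}\label{prop:semigroup}
There is $S\in\mathcal S$ with $S_{t+s}=S_tS_s$ for all $s,t\geq0$.
\end{proposition}

\begin{proof}
We write $S\leq S'$ if $S_tE\subset S'_tE$ for all $t$ and $E$. A non-empty, upward directed collection of families satisfying (S1) and (S2) has a supremum, defined for each $E$ by Lemma~\ref{lem:relaxed}(iv). This supremum satisfies (S2) because it is a least upper bound. It satisfies (S1) because both conditions of Definition~\ref{def:barrier} are preserved under countable unions of paths with the same initial set.

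Let $\bar S$ be the supremum of a non-empty chain in $\mathcal S$. Every member $S$ of the chain satisfies
\[
S_{t+s}E\subset S_tS_sE\subset S_t\bar S_sE\subset\bar S_t\bar S_sE .
\]
Hence $\bar S$ satisfies (S3) and belongs to $\mathcal S$. By Proposition~\ref{prop:least} and Zorn's lemma, $\mathcal S$ has a maximal element $S$.

For a finite set $\Pi=\{s_1<\dots<s_m\}\subset(0,\infty)$, let $S^\Pi$ be the flow restarted at the times in $\Pi$. That is, $S^\Pi_t=S_t$ for $t<s_1$, and
\[
S_t^\Pi=S_{t-s_j}S_{s_j-s_{j-1}}\cdots S_{s_2-s_1}S_{s_1}\qquad\text{if }s_j=\max(\Pi\cap(0,t]).
\]
Clearly $S^\Pi$ satisfies (S2). It satisfies (S1) by Lemma~\ref{lem:relaxed}(ii), and because a barrier restricted to a subinterval of time is again a barrier. By (S2) and (S3), adding a point to $\Pi$ can only increase $S^\Pi$. The families $S^\Pi$ are therefore directed upwards. Their supremum $\hat S$ satisfies (S1), (S2), and $\hat S\geq S^\emptyset=S$.

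Let $s>0$. For any $\Pi$, set $\Pi'=(\Pi-s)\cap(0,\infty)$. Then
\[
S^\Pi_{t+s}E\subset S^{\Pi\cup\{s\}}_{t+s}E=S_t^{\Pi'}S_s^{\Pi}E\subset\hat S_t\hat S_sE .
\]
Taking the supremum over $\Pi$ shows that $\hat S$ satisfies (S3). By maximality, $\hat S=S$. In particular, $S_tS_sE=S^{\{s\}}_{t+s}E\subset S_{t+s}E$, which is the reverse of (S3).
\end{proof}

With the semigroup at hand, Ilmanen's restarting argument~\cite{Ilm} applies. As in~\cite{ADMS}, we match the measure with the perimeter before we identify the curvature.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be given by Proposition~\ref{prop:semigroup}, so that (iii) holds. Fix $E\in\cX$ and let $U_t=S_tE$. The semigroup property implies that
\begin{equation}\label{eq:restart}
(U_{s+t})_{t\geq0}\in\cR(U_s)\qquad\text{for every }s\geq0.
\end{equation}
By Lemma~\ref{lem:relaxed}(i), the function $t\mapsto P(U_t)$ is non-increasing, and the H\"older estimate holds.

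For $n\in\mathbb N$, we use~\eqref{eq:restart} and Lemma~\ref{lem:relaxed}(ii) at the times $j/n$, $j=1,\dots,n^2$. This does not change the path $U$. By~\eqref{eq:apriori}, it yields a $0$-solution $(\chi_U,\mu_n)$ starting from $E$ such that
\[
\mu_n\big(\{\tfrac jn\leq t<\tfrac{j+1}n\}\big)\leq\tfrac1nP(U_{j/n})\qquad\text{for }0\leq j<n^2 .
\]
For integers $T\leq n$, the monotonicity of the perimeter gives
\[
\mu_n(\{t<T\})\leq\frac{P(E)}n+\int_0^TP(U_t)\,dt .
\]
By Lemma~\ref{lem:closure}, a subsequence converges to a measure $\mu$ for which $(\chi_U,\mu)$ is a $0$-solution. Its marginal satisfies $\bar\mu(\{t<T\})\leq\lambda(\{t<T\})$ for every integer $T$. In view of~\eqref{eq:marginal}, this forces $\bar\mu=\lambda$, and then
\[
\int_{\{t<T\}}\big(1-p\cdot\nu(x,t)\big)\,d\mu=0 .
\]
Since $|p|\leq1$, we conclude that $p=\nu(x,t)$ holds $\mu$-a.e.

Let $V(x,t)$ be the mean of $v$ in the disintegration of $\mu$ with respect to $\lambda$. By Jensen's inequality, $\int\zeta V^2\,d\lambda\leq\int\zeta v^2\,d\mu$ for every Borel function $\zeta\geq0$ on $Q$. In particular, $V\in L^2(\lambda)$. Now~\eqref{R2} and~\eqref{R3} become~\eqref{eq:velocity} and~\eqref{eq:motion}. Inequality~\eqref{eq:stop2} gives~\eqref{eq:Brakke} for $t_1=0$, and the choice $\zeta=1$ gives~\eqref{eq:energy}. This proves (i).

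Finally, $V$ is determined by the path, because $V\lambda=\partial_t\chi_U$ for $t>0$. Applying what we have shown to the initial datum $U_{t_1}$ therefore proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Rd}]
By parabolic scaling, we may assume that the initial set $E$ lies in $B_{1/4}$. We regard it as a subset of $\T^d$ and take $\Phi=\Psi=\emptyset$. Let $\beta\in C^\infty(\T^d)$ equal $|x|^2-\frac1{16}$ near $\overline{B_{1/4}}$ and be positive outside $\overline{B_{1/4}}$. This is a time-independent barrier, so (S1) gives $U_t=S_tE\subset B_{1/4}$ for all $t$. Thus $U$ is a BV solution in $\R^d$. As all vector fields are admissible, \eqref{eq:motion} is an equality. It shows that, for a.e.\ $t$, the unit-density varifold of $\partial^*U_t$ has the generalized mean curvature vector $V\nu$. Hence~\eqref{eq:Brakke} is Brakke's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
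We have $E\in\cX$, and we set $U_t=S_tE$. By (S1) and the semigroup property, $(U_{s+t})_{t\geq0}$ respects barriers for every $s\geq0$. Proposition~\ref{prop:sandwich} below gives~\eqref{eq:sandwich}, which proves (i).

If $\{u=\gamma\}$ is a null set, then $U_t=\{u(\cdot,t)>\gamma\}$ for a.e.\ $t$, and also for $t=0$. Definition~\ref{def:BV} is not affected by changes on a null set of positive times. Since the sets $\{u=\gamma\}$ are pairwise disjoint, at most countably many of them have positive measure. This proves (ii).
\end{proof}

We end this section with the example. Its exceptional super-level sets contain slits, which are invisible to the perimeter but open up under the level set flow.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $I_k=(2^{-2k-1},2^{-2k})$ for $k\geq1$. Choose $h\in C^\infty(\T)$ with $h(0)=0$ such that $h'=0$ on each $\overline{I_k}$, $h'>0$ on the rest of $(0,\frac12)$, and $h'<0$ on $(\frac12,1)$. The values $\gamma_k$ of $h$ on $I_k$ are positive and strictly decreasing. Choose $b\in C^\infty(\T;[0,1])$ with $\{b>0\}=\bigcup_kI_k$ and with $b<\gamma_{k-1}-\gamma_k$ on $I_k$ for $k\geq2$. We set
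\[
g(x)=h(x_1)+b(x_1)\sin^4(\pi x_2),\qquad\psi=-\phi\equiv\max g+2 .
\]
These data are well-prepared: with $L=\max g$ and $\ell=1$, the two sets of critical points in~\cite[Definition~2.2]{LT} are empty.

Fix $k$. The set $J_k=\{h>\gamma_k\}$ is an interval whose left endpoint is the right endpoint of $I_k$, and $\{h+b>\gamma_k\}=I_k\cup J_k$. Up to a null set, $\{g>\gamma_k\}$ is therefore the slab $\overline{I_k\cup J_k}\times\T^{d-1}$, which has perimeter $2$. We claim that
\begin{equation}\label{eq:example}
\{u(\cdot,t)>\gamma_k\}=J_k\times\T^{d-1}\qquad\text{for }t>2 .
\end{equation}
This smaller slab also has perimeter $2$. If the super-level sets formed a BV solution, then~\eqref{eq:energy} would give $V=0$. By~\eqref{eq:velocity}, they would then agree with the initial set for a.e.\ $t$, which contradicts~\eqref{eq:example}.

It remains to prove~\eqref{eq:example}. The functions $h(x_1)$ and $(h+b)(x_1)$ are stationary viscosity solutions, as one sees by taking $q=\pm e_1$ in Definition~\ref{def:viscosity}. Viscosity solutions with ordered initial data remain ordered~\cite[Theorem~5.4]{LT}, so $h\leq u\leq h+b$. In particular, $u=\gamma_k$ for $x_1\in\partial I_k$, and it suffices to show that $u\leq\gamma_k$ for $x_1\in I_k$ and $t>2$.

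Suppose that $\eta\geq0$ is smooth on $\overline D\times[0,\infty)$, that $\partial_t\eta\geq(I-q\otimes q):\nabla^2\eta$ for all $q\in N(\nabla\eta)$, and that $u\leq\eta$ on the parabolic boundary. Then $u\leq\eta$ throughout. Otherwise $u-\eta-\alpha/(T-t)$ would have a positive interior maximum for suitable $\alpha,T>0$, contrary to Definition~\ref{def:viscosity}. We first apply this on $D=I_k\times\T^{d-1}$ with $\eta=\gamma_k+\sin^4(\pi x_2)$, whose Hessian is non-positive at its critical points. It follows that $u\leq\gamma_k$ for $x_1\in I_k$ and $x_2\in\mathbb Z$. We may then apply it on $D=I_k\times(0,1)\times\T^{d-2}$ with
\[
\eta=\gamma_k+\exp\big(n(2-x_1^2-x_2^2-t)\big).
\]
Here $\nabla\eta\neq0$, $\partial_t\eta=-n(\eta-\gamma_k)$, and $(I-q\otimes q):\nabla^2\eta=-2n(\eta-\gamma_k)$. Letting $n\to\infty$ gives $u\leq\gamma_k$ on $\overline D$ for $t>2$.
\end{proof}

\section{Appendix}\label{appendix}

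Here we compare paths that respect barriers with viscosity solutions. Without obstacles, results of this kind are classical; see~\cite{Ilm,AS,BN}. We use the following definition, as in~\cite{ES1,LT}.

\begin{definition}\label{def:viscosity}
A function $u\in C(Q)$ with $\phi\leq u\leq\psi$ and $u(\cdot,0)=g$ is a viscosity solution of~\eqref{eq:levelset} if the following hold for every smooth $\eta$ and every $(x_0,t_0)\in Q$ with $t_0>0$.
\begin{enumerate}[(i)]
\item If $u-\eta$ has a local maximum at $(x_0,t_0)$ and $u(x_0,t_0)>\phi(x_0)$, then at this point $\partial_t\eta\leq(I-q\otimes q):\nabla^2\eta$ for some $q\in N(\nabla\eta)$.
\item If $u-\eta$ has a local minimum at $(x_0,t_0)$ and $u(x_0,t_0)<\psi(x_0)$, then at this point $\partial_t\eta\geq(I-q\otimes q):\nabla^2\eta$ for some $q\in N(\nabla\eta)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:sandwich}
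Let $u$ be a viscosity solution of~\eqref{eq:levelset}, let $\gamma\in\R$, and let $\Phi,\Psi$ be given by~\eqref{eq:obstacles}. Let $U$ be a continuous path in $\cX$ such that $(U_{s+t})_{t\geq0}$ respects barriers for every $s\geq0$. If $\{g>\gamma\}\subset U_0\subset\{g\geq\gamma\}$, then~\eqref{eq:sandwich} holds.
\end{proposition}

\begin{proof}
Replacing $(u,\phi,\psi,\gamma,U)$ by $(-u,-\psi,-\phi,-\gamma,U^c)$ exchanges the two inclusions, so we prove only the first. Let $O$ be the largest relatively open subset of $Q$ on which $\chi_U=1$ a.e., and let $Z=Q\setminus O$. We have $\Phi\times[0,\infty)\subset O$. Since $U$ is continuous, the slice of $O$ at any time $t$ is contained in $U_t$. It is thus enough to show that $u\leq\gamma$ on $Z$.

For a given point $x_0\in\Omega$, we will use the function $\kappa(x)=\big(\sum_i\sin^2\pi(x_i-x_{0,i})\big)^2$. It is positive away from $x_0$ and vanishes to fourth order at $x_0$.

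\emph{Step 1: If $g(x_0)>\gamma$, then $(x_0,0)\in O$.} Choose $c>0$ with $\{\kappa\leq c\}\subset\{g>\gamma\}$. For large $K$, the function $\beta=c-\kappa-Kt$ is a barrier. It is negative on $\overline\Psi$, where $g\leq\psi\leq\gamma$. The claim follows from condition (a) of Definition~\ref{def:barrier}.

\emph{Step 2: A viscosity inequality on $Z$.} Let $\eta$ be smooth, and suppose that $\eta|_Z$ has a local maximum at $(x_0,t_0)\in Z$, where $t_0>0$ and $x_0\notin\overline\Psi$. We claim that, at this point,
\begin{equation}\label{eq:super}
\partial_t\eta\geq(I-q\otimes q):\nabla^2\eta\qquad\text{for some }q\in N(\nabla\eta).
\end{equation}
We may assume that $\eta$ is defined on all of $Q$ and that $\eta(x_0,t_0)=0$. Choose $0<r<\min\{t_0,\frac12\}$ such that $B_r(x_0)\cap\overline\Psi=\emptyset$ and $\eta\leq0$ on $Z\cap(B_r(x_0)\times[t_0-r,t_0+r])$. Then choose $K>0$ such that $K\kappa>\eta+1$ whenever $x\notin B_r(x_0)$ and $|t-t_0|\leq r$. For $L>0$ and $0<\tau\leq\min\{r,K/L\}$, consider
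\[
\beta=\eta+\tau^2-(t-t_0)^2-\big(2K+L(t-t_0)\big)\kappa\qquad\text{for }|t-t_0|\leq\tau .
\]
The factor in front of $\kappa$ lies in $[K,3K]$. Hence $\beta<0$ outside $B_r(x_0)$, and the spatial derivatives of $\beta$ are bounded independently of $L$. Moreover, $\partial_t\beta=\partial_t\eta-2(t-t_0)-L\kappa$.

Suppose that~\eqref{eq:super} fails. Inequality~\eqref{eq:barrier} is an open condition on $(\partial_t\beta,\nabla\beta,\nabla^2\beta)$, and it persists when $\partial_t\beta$ is decreased. Hence there is $r_1\in(0,r)$, independent of $L$, such that $\beta$ satisfies~\eqref{eq:barrier} for $x\in B_{r_1}(x_0)$, provided that $\tau\leq r_1$. For large $L$, the term $-L\kappa$ ensures~\eqref{eq:barrier} outside $B_{r_1}(x_0)$ as well. We fix such an $L$ and take $\tau=\min\{r_1,K/L\}$. Then $\beta$ is a barrier, up to a translation in time.

At time $t_0-\tau$ we have $\beta\leq\eta$. The set $\{\beta(\cdot,t_0-\tau)>0\}$ therefore lies in the corresponding slice of $O$, and hence in $U_{t_0-\tau}$. By condition (a), $\chi_U=1$ a.e.\ on $\{\beta>0\}$. Since $\beta(x_0,t_0)=\tau^2>0$, this gives $(x_0,t_0)\in O$, a contradiction.

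\emph{Step 3: Doubling of variables.} Suppose that $u>\gamma$ somewhere on $Z$. Then there are $T,\alpha>0$ such that $u-\alpha/(T-t)>\gamma+\alpha$ at some point of $Z$ with $t<T$. We extend $u$ and $Z$ periodically and maximize
\[
u(x,t)-\varphi_n(x,t,y,s),\qquad\varphi_n=n\big(|x-y|^4+(t-s)^2\big)+\frac\alpha{T-t},
\]
over $(x,t)\in\R^d\times[0,T)$ and $(y,s)\in Z$. Along a subsequence and up to integer translations, the maximizers $(x_n,t_n)$ and $(y_n,s_n)$ converge to a common point $(x_*,t_*)\in Z$ with $u(x_*,t_*)>\gamma$. By Step~1, $t_*>0$. Since $x_*\notin\Phi$, we have $u(x_*,t_*)>\phi(x_*)$. Since $\psi(x_*)\geq u(x_*,t_*)>\gamma$, we have $x_*\notin\overline\Psi$. For a fixed large $n$, Definition~\ref{def:viscosity}(i) thus applies near $(x_n,t_n)$, and Step~2 applies near $(y_n,s_n)$. As $N$ has a closed graph, both inequalities extend to the closures of the second-order semijets.

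We apply the theorem on sums~\cite[Theorem~3.2]{CIL}, in the space-time variables, to $u$ and to the zero function on the locally compact set $Z$. It provides elements of $\overline J^{2,+}u(x_n,t_n)$ and $\overline J_Z^{2,-}0(y_n,s_n)$ with the same spatial gradient $\xi=4n|x_n-y_n|^2(x_n-y_n)$. Their time derivatives $a_1,a_2$ and their matrices $\mathbf M_1,\mathbf M_2$ satisfy
\[
a_1-a_2=\frac\alpha{(T-t_n)^2}>0,\qquad
\begin{pmatrix}\mathbf M_1&0\\0&-\mathbf M_2\end{pmatrix}\leq H+H^2,
\]
where $H$ is the full Hessian of $\varphi_n$. For $e\in\R^d$, the matrix $H$ annihilates $(e,0,e,0)$. If $\xi=0$, it also annihilates $(e,0,0,0)$ and $(0,0,e,0)$. Hence the spatial blocks satisfy $M_1\leq M_2$, and $M_1\leq0\leq M_2$ if $\xi=0$. For some $q_1,q_2\in N(\xi)$, which coincide if $\xi\neq0$, we obtain
\[
a_1\leq(I-q_1\otimes q_1):M_1\leq(I-q_2\otimes q_2):M_2\leq a_2 .
\]
This contradicts $a_1>a_2$.
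\end{proof}

\begin{thebibliography}{ADMS26}

\bibitem[ACN12]{ACN}
L.~Almeida, A.~Chambolle, and M.~Novaga.
Mean curvature flow with obstacles.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 29:667--681, 2012.

\bibitem[ADMS26]{ADMS}
C.~A. Antonini, A.~De~Rosa, M.~Morini, and S.~Stuvard.
Elliptic regularization for anisotropic mean curvature flow.
arXiv:2611.27789, 2026.

\bibitem[AS96]{AS}
L.~Ambrosio and H.~M. Soner.
Level set approach to mean curvature flow in arbitrary codimension.
\emph{J. Differential Geom.}, 43:693--737, 1996.

\bibitem[BK23]{BK}
R.~H. Bamler and B.~Kleiner.
On the multiplicity one conjecture for mean curvature flows of surfaces.
arXiv:2312.02106, 2023.

\bibitem[BN98]{BN}
G.~Bellettini and M.~Novaga.
Comparison results between minimal barriers and viscosity solutions for geometric evolutions.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 26:97--131, 1998.

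\bibitem[Bra78]{Bra}
K.~A. Brakke.
\emph{The motion of a surface by its mean curvature}.
Princeton University Press, 1978.

\bibitem[CGG91]{CGG}
Y.~G. Chen, Y.~Giga, and S.~Goto.
Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations.
\emph{J. Differential Geom.}, 33:749--786, 1991.

\bibitem[CIL92]{CIL}
M.~G. Crandall, H.~Ishii, and P.-L. Lions.
User's guide to viscosity solutions of second order partial differential equations.
\emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem[DGS26]{DS}
D.~De~Gennaro and S.~Stuvard.
The Brakke-BV structure of flat flows.
arXiv:2610.15511, 2026.

\bibitem[DL89]{DiL}
R.~J. DiPerna and P.-L. Lions.
Ordinary differential equations, transport theory and Sobolev spaces.
\emph{Invent. Math.}, 98:511--547, 1989.

\bibitem[DPL18]{DL}
G.~De~Philippis and T.~Laux.
Implicit time discretization for the mean curvature flow of mean convex sets.
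arXiv:1806.02716, 2018.

\bibitem[ES91]{ES1}
L.~C. Evans and J.~Spruck.
Motion of level sets by mean curvature. I.
\emph{J. Differential Geom.}, 33:635--681, 1991.

\bibitem[ES95]{ES4}
L.~C. Evans and J.~Spruck.
Motion of level sets by mean curvature. IV.
\emph{J. Geom. Anal.}, 5:77--114, 1995.

\bibitem[HL21]{HL}
S.~Hensel and T.~Laux.
A new varifold solution concept for mean curvature flow: Convergence of the Allen--Cahn equation and weak-strong uniqueness.
arXiv:2109.04233, 2021.

\bibitem[IKK17]{IKK}
K.~Ishii, H.~Kamata, and S.~Koike.
Remarks on viscosity solutions for mean curvature flow with obstacles.
In \emph{Mathematics for nonlinear phenomena: analysis and computation}. Springer, 2017.

\bibitem[Ilm94]{Ilm}
T.~Ilmanen.
Elliptic regularization and partial regularity for motion by mean curvature.
\emph{Mem. Amer. Math. Soc.}, 108(520), 1994.

\bibitem[KLT26]{KLT}
F.~Kr\"amer, T.~Laux, and K.~Takasao.
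Generic mean curvature flow with rough weights.
arXiv:2610.21545, 2026.

\bibitem[KT14]{KT}
K.~Kasai and Y.~Tonegawa.
A general regularity theory for weak mean curvature flow.
\emph{Calc. Var. Partial Differential Equations}, 50:1--68, 2014.

\bibitem[LS95]{LS}
S.~Luckhaus and T.~Sturzenhecker.
Implicit time discretization for the mean curvature flow equation.
\emph{Calc. Var. Partial Differential Equations}, 3:253--271, 1995.

\bibitem[LSU68]{LSU}
O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva.
\emph{Linear and quasilinear equations of parabolic type}.
American Mathematical Society, 1968.

\bibitem[LT25]{LT}
T.~Laux and K.~Takasao.
Generic mean curvature flow with obstacles.
arXiv:2507.06150, 2025.

\bibitem[Mer14]{Mer}
G.~Mercier.
Mean curvature flow with obstacles: a viscosity approach.
Preprint, 2014.

\bibitem[MN15]{MN}
G.~Mercier and M.~Novaga.
Mean curvature flow with obstacles: existence, uniqueness and regularity of solutions.
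\emph{Interfaces Free Bound.}, 17:399--426, 2015.

\bibitem[NT24]{NT}
K.~Nik and K.~Takasao.
On an obstacle problem for the Brakke flow with a generalized right-angle boundary condition.
arXiv:2404.03763, 2024.

\bibitem[ST24]{ST}
S.~Stuvard and Y.~Tonegawa.
On the existence of canonical multi-phase Brakke flows.
\emph{Adv. Calc. Var.}, 17:33--78, 2024.

\bibitem[Tak21]{Tak}
K.~Takasao.
On obstacle problem for Brakke's mean curvature flow.
arXiv:2102.06375, 2021.

\bibitem[UL24]{UL}
A.~Ullrich and T.~Laux.
Generic level sets in mean curvature flow are BV solutions.
\emph{J. Geom. Anal.}, 34, 2024.

\end{thebibliography}

\end{document}
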